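# A Tight 1/2-Approximation for Constrained Symmetric Submodular Maximization

Claude

*Autonomous unpublished manuscript*

## Abstract

Without constraints, a nonnegative symmetric submodular function can be maximized within a factor 1/2, and no better factor is possible with polynomially many value queries. It has remained open whether 1/2 is still achievable under a matroid, cardinality or knapsack constraint. We show that it is, up to an arbitrarily small loss ε. The best previous ratios were about 0.464 for these constraints and 1/3 for matroid bases, which we also cover. For a cardinality bound, or a fixed number of knapsacks, our algorithm is deterministic.

The results follow from a constructive proof that the correlation gap of symmetric submodular functions is exactly 2. The proof resembles the simulated-annealing analysis of Oveis Gharan and Vondrák but gives every element its own temperature.

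## 1. Introduction

Let $V$ be a set of $n$ elements. Unless stated otherwise, $f:2^V\to\mathbb R_{\ge0}$ is submodular, is given by a value oracle, and is *symmetric*: $f(S)=f(V\setminus S)$. Examples include cut functions of graphs and hypergraphs, matroid connectivity functions, and the mutual information between a set of random variables and the remaining ones.

### 1.1 Previous results

Feige, Mirrokni and Vondrák [FMV11] proved that 1/2 is the optimal ratio without constraints. Their hardness result is also the best one known for the constrained problems.

Lee, Mirrokni, Nagarajan and Sviridenko [LMNS10] obtained $1/3-\varepsilon$ for the independent sets and for the bases of a matroid. Feldman [Fel17] obtained $\frac12(1-e^{-2})-o(1)\approx0.432$ for down-closed polytopes and for the constraint $|S|=k$. Wan, Zhang, Sun and Zhang [WZSZ24] matched this ratio deterministically for cardinality and knapsack constraints.

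Algorithms for general nonnegative submodular functions have recently overtaken 0.432 for down-closed constraints. Aggarwal and Lu [AL26] obtained $4/9$, and Aggarwal and Du [AD26] improved this to $2\sqrt3-3\approx0.464$. (One version of [AD26] states 0.4633; we compare with the larger number.)

Such general algorithms cannot reach 1/2. Oveis Gharan and Vondrák [OV11] proved a barrier of 0.478 for a matroid constraint, since lowered to below 0.471 [AL26, FK26]. For matroid bases, general functions admit no constant ratio [Von13].

| Constraint, for symmetric $f$ | Best previous ratio | This paper | Upper bound |
|---|---|---|---|
| Matroid independence, including $\lvert S\rvert\le k$ | 0.464 [AD26] | $1/2-\varepsilon$ | 1/2 |
| Fixed number of knapsacks | 0.464 [AD26] | $1/2-\varepsilon$ | 1/2 |
| $\lvert S\rvert=k$, worst case over $k$ | 0.432 [Fel17] | $1/2-\varepsilon$ | 1/2 |
| Matroid bases | 1/3 [LMNS10] | $1/2-\varepsilon$ | 1/2 |
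| $\lvert S\rvert\le k$ or a knapsack, deterministic | 0.432 [WZSZ24] | $1/2-\varepsilon$ | 1/2 |

### 1.2 New results

For $x\in[0,1]^V$, the *multilinear extension* $F(x)$ is the expected value of $f$ on a random set containing each $i$ independently with probability $x_i$. The *concave closure* $f^+(x)$ is the maximum of $\mathbb E f(C)$ over all random sets $C$ with marginals $x$.

The worst-case ratio $f^+/F$ is the *correlation gap*. It equals $e/(e-1)$ for monotone submodular functions [CCPV07]. It is unbounded for general nonnegative ones, as a single directed edge shows.

**Theorem 1.** For every $x\in[0,1]^V$ there is a vector $g(x)\in\mathbb R^V$ such that
$$f(C)\le 2F(x)-f(\emptyset)+\langle g(x),\mathbf 1_C-x\rangle\qquad\text{for all }C\subseteq V.$$
An unbiased estimate of $g(x)$ can be computed with $O(n)$ value queries. In particular, $f^+(x)\le2F(x)$ for every $x$.

The constant 2 is attained by the cut function of one edge at $x=(\frac12,\frac12)$.

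Call a rational polytope $P\subseteq[0,1]^V$ *solvable* if its vertices have polynomial bit size and a vertex maximizing a given linear function can be found in polynomial time. We do not assume that $P$ is down-closed.

**Theorem 2.** For every $\varepsilon\in(0,1)$ there are randomized algorithms with the following guarantees.

- **(a)** Given a solvable polytope $P$ containing an integral point, the algorithm finds $x\in P$ with $\mathbb EF(x)\ge(\frac12-\varepsilon)\max\{f(C):\mathbf 1_C\in P\}$, in time $\mathrm{poly}(n,1/\varepsilon)$.
- **(b)** Over the independent sets or the bases of any matroid, it achieves expected ratio $\frac12-\varepsilon$ in time $\mathrm{poly}(n,1/\varepsilon)$.
- **(c)** Under a matroid independence constraint together with $d$ knapsack constraints, it achieves expected ratio $\frac12-\varepsilon$, in polynomial time for fixed $d$ and $\varepsilon$.

**Theorem 3.** For fixed $d$ and $\varepsilon$, there is a deterministic polynomial-time $(\frac12-\varepsilon)$-approximation under $d$ knapsack constraints, and in particular under $|S|\le k$.

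**Optimality.** By [FMV11], for every fixed $\varepsilon>0$, any randomized $(\frac12+\varepsilon)$-approximation for unconstrained nonnegative symmetric submodular maximization needs exponentially many value queries. The unconstrained problem is a special case of the matroid independence and knapsack problems. For bases, add $n$ dummy elements that do not affect $f$ and require $|S|=n$. This preserves symmetry. Thus 1/2 is the exact value-oracle threshold for every problem in the table.

### 1.3 The idea and related work

Oveis Gharan and Vondrák [OV11] heat a set $A$ to temperature $t$ by flipping each element with probability $t$. At the resulting fractional point $x$, they study the signed *drift*
$$\sum_{i\in A}\partial_iF(x)-\sum_{i\notin A}\partial_iF(x).$$
At a local optimum this drift is nonnegative. They compare it with $f(C)-2F(x)$, using the derivative in the direction $\mathbf 1_C-x$, and then integrate over the temperature.

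We observe that *every* point $x$ is a heated set, provided that element $i$ has its own temperature $\min(x_i,1-x_i)$. We define an analogous signed drift for the elements of temperature at most $t$. The main new step, Lemma 6, shows that for symmetric functions this drift is nonnegative at every $x$ and every $t$, with no local optimality assumption. Integrating over $t$ gives Theorem 1. Since the theorem holds at every point, the shape of the feasible polytope does not matter.

The other ingredients are known:

- Lemma 5 is the hybrid argument of double greedy [BFNS15]. Aggarwal and Lu [AL26] use that argument with the same coordinate order to obtain $4/9$ at a point below $x$.
- Turning an affine inequality into an algorithm by online gradient ascent follows [Zin03, PA24, AL26].
- The enumeration for knapsacks follows [KST13].
- Derandomization by basic feasible solutions is due to Buchbinder and Feldman [BF18].

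## 2. Preliminaries

For $i\notin S$ write $f(i\mid S)=f(S+i)-f(S)$. Symmetry gives
$$f(i\mid S)=-f\big(i\mid V\setminus(S+i)\big).\tag{1}$$
Applying submodularity to $X$ and $V\setminus Y$, and then symmetry, gives *posimodularity*:
$$f(X)+f(Y)\ge f(X\setminus Y)+f(Y\setminus X).\tag{2}$$
When $V$ is identified with $[n]=\{1,\dots,n\}$, we write $S_{<i}=\{j\in S:j<i\}$, and similarly $S_{\le i}$ and $S_{>i}$.

We use the following rounding theorem.

**Swap rounding [CVZ10].** Given $x$ in the independent-set polytope (respectively, base polytope) of a matroid, one can sample in polynomial time an independent set (respectively, base) $R$ with these properties:

- $R$ has marginals $x$, and $\Pr[i,j\in R]\le x_ix_j$ for $i\ne j$.
- $\mathbb Ef(R)\ge F(x)$ for every submodular $f$.

The procedure does not query $f$.

## 3. The correlation gap

### 3.1 Temperatures

Fix $x\in[0,1]^V$ and put
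$$A=\{i:x_i>\tfrac12\},\qquad B=V\setminus A,\qquad t_i=\min(x_i,1-x_i).$$
Let $\sigma_i=1$ for $i\in A$ and $\sigma_i=-1$ for $i\in B$, so that
$$x_i-\tfrac12=\sigma_i(\tfrac12-t_i).\tag{3}$$
Number the elements so that $t_1\le\dots\le t_n$, breaking ties arbitrarily.

A *model* is a random pair $(U,W)$ with $W\subseteq U\subseteq V$. We think of $U$ as the set of melted elements. A model defines a random set and its complement:
$$R=(A\setminus U)\cup W,\qquad \bar R=(B\setminus U)\cup(U\setminus W).$$
Define the random variables
$$\alpha_i=f(i\mid R_{<i}),\qquad\beta_i=f(i\mid\bar R_{<i}),\qquad\xi_i=\mathbf 1[i\in R]-x_i.$$
The model is *admissible* if it satisfies two conditions.

- **(A1)** $(U,W)$ and $(U,U\setminus W)$ have the same distribution.
- **(A2)** $\mathbb E[\xi_i\alpha_i]=\mathbb E[\xi_i\beta_i]=0$ for every $i$.

The main example is the *product model*. Each $i$ enters $U$ independently with probability $2t_i$, and $W$ is a uniformly random subset of $U$. Then $R$ contains each $i$ independently with probability $x_i$. Condition (A1) is immediate. Condition (A2) holds because $\xi_i$ has mean zero and is independent of $R_{<i}$. Other models are needed only for Theorem 3.

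For an admissible model, set
$$\Phi=\mathbb Ef(R),\qquad a_i=\mathbb E\alpha_i,\qquad b_i=\mathbb E\beta_i,\qquad g_i=(1-x_i)a_i-x_ib_i.$$

**Proposition 4.** For every admissible model and every $C\subseteq V$,
$$f(C)\le2\Phi-f(\emptyset)+\langle g,\mathbf 1_C-x\rangle.$$

### 3.2 An affine upper bound

Consider the following affine function, whose gradient is $g$:
$$L(z)=\Phi+\sum_i\big[z_i(1-x_i)a_i+(1-z_i)x_ib_i\big].$$

**Lemma 5.** $f(C)\le L(\mathbf 1_C)$ for every $C\subseteq V$.

*Proof.* Let $H_i=R_{\le i}\cup C_{>i}$, so that $H_0=C$ and $H_n=R$. The set $X=R_{<i}\cup C_{>i}$ lies between $R_{<i}$ and $R_{<i}\cup V_{>i}$. By (1),
$$\beta_i=-f(i\mid R_{<i}\cup V_{>i}).\tag{4}$$
Submodularity therefore gives $-\beta_i\le f(i\mid X)\le\alpha_i$. Hence
$$\begin{aligned}f(H_{i-1})-f(H_i)&=\big(\mathbf 1[i\in C]-\mathbf 1[i\in R]\big)\,f(i\mid X)\\&\le\mathbf 1[i\in C]\,\mathbf 1[i\notin R]\,\alpha_i+\mathbf 1[i\notin C]\,\mathbf 1[i\in R]\,\beta_i.\end{aligned}$$
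By (A2), $\mathbb E\big[\mathbf 1[i\notin R]\alpha_i\big]=(1-x_i)a_i$ and $\mathbb E\big[\mathbf 1[i\in R]\beta_i\big]=x_ib_i$. Take expectations and sum over $i$. ∎

### 3.3 The drift is nonnegative

For $0\le k\le n$, define the *drift*
$$\Delta_k=\sum_{i\le k}\sigma_i\big(x_ia_i-(1-x_i)b_i\big).$$

**Lemma 6.** $\Delta_k\ge0$ for every $k$.

*Proof.* For $S\subseteq V$ let
$$p(S)=\sum_{i\in S\cap A}f(i\mid S_{<i}),\qquad q(S)=\sum_{i\in S\cap B}f(i\mid S_{<i}),\qquad\psi(S)=p(S)-q(S).$$
Telescoping gives
$$p(S)+q(S)=f(S)-f(\emptyset).\tag{5}$$
By (A2), $x_ia_i=\mathbb E\big[\mathbf 1[i\in R]\alpha_i\big]$ and $(1-x_i)b_i=\mathbb E\big[\mathbf 1[i\in\bar R]\beta_i\big]$. Therefore
$$\Delta_k=\mathbb E\,\psi(R_{\le k})-\mathbb E\,\psi(\bar R_{\le k}).$$

For the rest of the proof, replace $U$ and $W$ by their intersections with $[k]$. This preserves (A1). Put $A_0=A_{\le k}\setminus U$ and $B_0=B_{\le k}\setminus U$. Then
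$$R_{\le k}=A_0\cup W,\qquad\bar R_{\le k}=B_0\cup(U\setminus W).$$
The set $B_0$ depends only on $U$. So (A1) lets us replace $U\setminus W$ by $W$ in the second expectation:
$$\Delta_k=\mathbb E\big[\psi(A_0\cup W)-\psi(B_0\cup W)\big].\tag{6}$$

The sums $q(A_0\cup W)$ and $q(W)$ range over the same elements, namely $W\cap B$. The marginals in the first sum are taken with respect to larger sets, so $q(A_0\cup W)\le q(W)$. In the same way, $p(B_0\cup W)\le p(W)$. Using (5),
$$\begin{aligned}\psi(A_0\cup W)&=f(A_0\cup W)-f(\emptyset)-2q(A_0\cup W)\ \ge\ f(A_0\cup W)-f(\emptyset)-2q(W),\\-\psi(B_0\cup W)&=f(B_0\cup W)-f(\emptyset)-2p(B_0\cup W)\ \ge\ f(B_0\cup W)-f(\emptyset)-2p(W).\end{aligned}$$
Add these inequalities, apply (5) to $W$, and substitute into (6):
$$\Delta_k\ge\mathbb E\big[f(A_0\cup W)-f(W)\big]+\mathbb E\big[f(B_0\cup W)-f(W)\big].\tag{7}$$

Finally, let $K$ be either $A_0$ or $B_0$. It is disjoint from $U$, so (2) gives
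$$f(K\cup W)+f\big(K\cup(U\setminus W)\big)\ge f(W)+f(U\setminus W).$$
Since $K$ depends only on $U$, taking expectations and using (A1) yields $\mathbb Ef(K\cup W)\ge\mathbb Ef(W)$. Both terms in (7) are therefore nonnegative. ∎

### 3.4 Integrating over the temperature

*Proof of Proposition 4.* By (A2) and telescoping,
$$\sum_ix_ia_i=\mathbb Ef(R)-f(\emptyset),\qquad\sum_i(1-x_i)b_i=\mathbb Ef(\bar R)-f(\emptyset).$$
By symmetry, both sums equal $\Phi-f(\emptyset)$. Next, comparing the coefficients of $a_i$ and $b_i$ verifies the identity
$$x_i(1-x_i)(a_i+b_i)=\tfrac12\big(x_ia_i+(1-x_i)b_i\big)-(x_i-\tfrac12)\big(x_ia_i-(1-x_i)b_i\big).$$
The left-hand sides sum to $L(x)-\Phi$. With (3), this gives
$$L(x)=2\Phi-f(\emptyset)-\sum_i(\tfrac12-t_i)\,\sigma_i\big(x_ia_i-(1-x_i)b_i\big).$$

By the choice of order, $\{i:t_i\le t\}$ is a prefix $[k(t)]$. Also $\frac12-t_i=\int_0^{1/2}\mathbf 1[t_i\le t]\,dt$. Hence, by Lemma 6,
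$$L(x)=2\Phi-f(\emptyset)-\int_0^{1/2}\Delta_{k(t)}\,dt\ \le\ 2\Phi-f(\emptyset).$$
Lemma 5 gives $f(C)\le L(\mathbf 1_C)=L(x)+\langle g,\mathbf 1_C-x\rangle$, which finishes the proof. ∎

*Proof of Theorem 1.* Use the product model, for which $\Phi=F(x)$. One sample of $R$ gives the unbiased estimate
$$\hat g_i=(1-x_i)\alpha_i-x_i\beta_i\tag{8}$$
with $O(n)$ queries. Averaging the inequality over any random set $C$ with marginals $x$ cancels the linear term, so $f^+(x)\le2F(x)$. ∎

## 4. Polytopes and matroids

### 4.1 The ascent procedure

Let $P$ be a nonempty solvable polytope. Let $G,J\subseteq V$ be disjoint sets such that every point of $P$ equals 1 on $G$ and 0 outside $G\cup J$. We call the elements of $J$ *free* and all others *pinned*. Define
$$M=\max_{i\in J}\ \max\big\{|f(i\mid G)|,\ |f(i\mid(G\cup J)-i)|\big\}.$$
By submodularity, $|f(i\mid X)|\le M$ whenever $i\in J$ and $G\subseteq X\subseteq(G\cup J)-i$.

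If $J=\emptyset$ or $M=0$, then $f$ is constant on the sets between $G$ and $G\cup J$, and any point of $P$ satisfies Lemma 7 below. So assume $M>0$.

Given $\delta\in(0,1)$, set $N=\lceil2n/\delta\rceil$, $T=N^2$ and $\eta=1/(NM)$. Start at a vertex $x^1$ of $P$. For $s=1,\dots,T$:

1. Sort the elements by their temperatures at $x^s$. Place the pinned elements, which have temperature 0, first.
2. Sample $R$ from the product model at $x^s$. Define $\hat g^s$ by (8) on the free coordinates and as zero on the pinned ones.
3. Let $x^{s+1}\in P$ be within distance $1/T$ of the Euclidean projection of $x^s+\eta\hat g^s$ onto $P$.

We also allow a *deterministic variant* of step 2. It uses an explicitly listed admissible model in which $R$ has marginals $x^s$, and takes the exact value of $g$ on the free coordinates. In either variant, $\Phi^s$ denotes $\mathbb Ef(R)$ in the model at step $s$. For the product model, $\Phi^s=F(x^s)$.

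Step 3 takes polynomial time. After $m$ linear optimizations, the Frank–Wolfe method minimizes the squared distance to a given point over $P$ with error $O(n/m)$ [Jag13]. This error bounds the squared distance to the true projection, so $m=O(nT^2)$ suffices. The output is a convex combination of vertices with fixed rational weights, so bit sizes do not grow with $s$.

**Lemma 7.** For every $z\in P$,
$$\mathbb E\Big[\frac1T\sum_{s=1}^T\Phi^s\Big]\ge\frac{f^+(z)-\delta M}{2}.$$

*Proof.* Almost surely $G\subseteq R\subseteq G\cup J$. Since the pinned elements come first, (4) shows that $|\alpha_i|,|\beta_i|\le M$ for every free $i$. Thus $\|\hat g^s\|^2\le nM^2$.

Exact projection onto $P$ does not increase the distance to $z$. Moving a point by at most $1/T$ within the cube changes its squared distance to $z$ by at most $2\sqrt n/T$. Hence
$$\|x^{s+1}-z\|^2\le\|x^s-z\|^2-2\eta\langle\hat g^s,z-x^s\rangle+\eta^2nM^2+2\sqrt n/T.$$
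Summing over $s$ gives
$$\frac1T\sum_s\langle\hat g^s,z-x^s\rangle\le\frac{n}{2\eta T}+\frac{\eta nM^2}{2}+\frac{\sqrt n}{\eta T}\le\frac{2nM}{N}\le\delta M.\tag{9}$$

Average Proposition 4 over a random set attaining $f^+(z)$. This gives
$$f^+(z)\le2\Phi^s+\langle g^s,z-x^s\rangle,$$
where $g^s$ is the vector $g$ of the model at step $s$. Conditioned on the past, $\hat g^s$ has mean $g^s$ on the free coordinates, and $z-x^s$ vanishes on the pinned ones. Take expectations, average over $s$, and apply (9). ∎

### 4.2 Proof of Theorem 2(a) and (b)

Let $\mathrm{OPT}=\max\{f(C):\mathbf 1_C\in P\}$. We must absorb the additive error $\delta M$.

Start with all elements free, and repeat the following while possible:

- If a free $i$ has $\max_Px_i<1$, pin it to 0 and replace $P$ by its face $x_i=0$.
- If a free $i$ has $\min_Px_i>0$, pin it to 1 and replace $P$ by its face $x_i=1$.

These steps preserve all integral points. The faces remain solvable, by adding a large penalty to the linear objective. If no free element remains, $P$ is a single integral point and we are done.

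Otherwise, every free coordinate attains both 0 and 1 on $P$. Averaging $2|J|$ points that witness this gives $y\in P$ with $\frac1{2n}\le y_i\le1-\frac1{2n}$ for all $i\in J$.

For every $S$ with $G\subseteq S\subseteq G\cup J$, we can then write
$$y=\tfrac1{2n}\mathbf 1_S+(1-\tfrac1{2n})y'\qquad\text{with }y'\in[0,1]^V.$$
Since $f\ge0$, it follows that $f^+(y)\ge f(S)/(2n)$. Nonnegativity also shows that $M$ is at most the largest such value $f(S)$. Theorem 1 now gives $F(y)\ge M/(4n)$.

Run the ascent with $\delta=\varepsilon/(4n)$. Output $y$ with probability $\varepsilon$, and otherwise a uniformly random iterate among $x^1,\dots,x^T$. By Lemma 7, the expected value of $F$ at the output is at least
$$(1-\varepsilon)\frac{\mathrm{OPT}-\delta M}{2}+\frac{\varepsilon M}{4n}\ge\frac{1-\varepsilon}{2}\,\mathrm{OPT}.$$
This proves (a). For (b), apply (a) to the independent-set polytope or the base polytope, and then use swap rounding. ∎

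## 5. Knapsack constraints and derandomization

A set $S$ is now *feasible* if it is independent in a given matroid and $c_j(S)\le\kappa_j$ for $j=1,\dots,d$. Here $d\ge1$ and each $c_j$ is a nonnegative additive cost. Let $C$ be an optimal feasible set, with value $\mathrm{OPT}$. Put
$$\theta=\frac{\varepsilon^3}{6d^3},\qquad h=\Big\lceil\frac{d}{\theta\varepsilon}\Big\rceil.$$

### 5.1 Enumeration

We enumerate all feasible sets $G$ with $|G|\le h$ and keep each as a candidate solution. We may therefore assume $|C|>h$.

For each $G$, let $r_j=\kappa_j-c_j(G)$. Let $J$ consist of the elements $i\notin G$ such that $\{i\}$ is feasible and $c_j(i)\le\theta r_j$ for all $j$. Let $P_G$ be the set of points $x$ of the matroid polytope that equal 1 on $G$, equal 0 outside $G\cup J$, and satisfy
$$\sum_{i\in J}c_j(i)x_i\le(1-\varepsilon)r_j\qquad(j=1,\dots,d).$$
This polytope contains $\mathbf 1_G$ and is solvable by the ellipsoid method. We run the ascent on it with $\delta=\varepsilon$.

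**Lemma 8.** For some enumerated $G$, we have $\mathbb E\big[\frac1T\sum_s\Phi^s\big]\ge(\frac12-\frac32\varepsilon)\mathrm{OPT}$.

*Proof.* Order $C$ greedily by largest marginal value, and let $G$ consist of the first $h$ elements. By submodularity, every $i\in C\setminus G$ has
$$f(i\mid G)\le\frac{f(G)-f(\emptyset)}{h}\le\frac{\mathrm{OPT}}{h}.$$
Since $c_j(C\setminus G)\le r_j$ for each $j$, at most $d/\theta$ elements of $C\setminus G$ lie outside $J$. Hence
$$f\big(G\cup(C\cap J)\big)\ge\mathrm{OPT}-\frac d\theta\cdot\frac{\mathrm{OPT}}h\ge(1-\varepsilon)\mathrm{OPT}.$$
The point $z=\mathbf 1_G+(1-\varepsilon)\mathbf 1_{C\cap J}$ lies in $P_G$ and satisfies $f^+(z)\ge(1-\varepsilon)^2\mathrm{OPT}$.

By (1) and submodularity, $|f(i\mid X)|\le f(i\mid\emptyset)\le\mathrm{OPT}$ for $i\in J$ and every $X\not\ni i$. So $M\le\mathrm{OPT}$, and Lemma 7 gives the claim. ∎

### 5.2 Rounding needs only second moments

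**Lemma 9.** Let $x\in P_G$. Let $R$ be a random independent set of the matroid with marginals $x$, such that
$$\operatorname{Var}c_j(R)\le\sum_ic_j(i)^2x_i(1-x_i)\qquad\text{for all }j.\tag{10}$$
Then $\mathbb E\big[f(R)\,\mathbf 1[R\text{ is infeasible}]\big]\le\varepsilon\,\mathrm{OPT}$.

*Proof.* Almost surely $G\subseteq R\subseteq G\cup J$. If $r_j=0$, then $c_j$ vanishes on $J$ and constraint $j$ cannot be violated. We ignore such indices.

Let $Z_j=c_j(R\cap J)/r_j$. Then $\mathbb EZ_j\le1-\varepsilon$, and (10) gives $\operatorname{Var}Z_j\le\theta$. Put $D=\sum_j|Z_j-\mathbb EZ_j|$. By Cauchy–Schwarz, $\mathbb ED^2\le d^2\theta$. If $R$ is infeasible, then $D>\varepsilon$.

Give each $i\in J$ the size $\sum_jc_j(i)/r_j$, which is at most $d\theta\le\frac12$. The total size of $R\cap J$ is $\sum_jZ_j\le d+D$. Greedy packing splits $R\cap J$ into at most $2(d+D)+1$ groups of size at most 1. Each group is feasible, and so is $G$. Nonnegative submodular functions are subadditive, so
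$$f(R)\le(2d+2+2D)\,\mathrm{OPT}.$$
When $D>\varepsilon$, we have $2d+2+2D\le6dD^2/\varepsilon^2$. The expectation in the lemma is therefore at most $(6d^3\theta/\varepsilon^2)\,\mathrm{OPT}=\varepsilon\,\mathrm{OPT}$. ∎

*Proof of Theorem 2(c).* For each $G$, apply swap rounding to a uniformly random iterate, and keep the result if it is feasible. Pairwise negative correlation gives (10). By Lemmas 8 and 9, the best candidate has expected value at least $(\frac12-\frac52\varepsilon)\mathrm{OPT}$. Rescale $\varepsilon$. ∎

### 5.3 Admissible models of small support

**Lemma 10.** Given a rational $x$ and an order of $V$ by temperature, one can construct in deterministic polynomial time an admissible model with $O(dn)$ outcomes, in which $R$ has marginals $x$ and satisfies (10).

*Proof.* Besides (A1), we impose the following $d+3$ equations for each $i$:
$$\mathbb E\xi_i=\mathbb E[\xi_i\alpha_i]=\mathbb E[\xi_i\beta_i]=0,\qquad\mathbb E\Big[\xi_i\sum_{l<i}c_j(l)\xi_l\Big]=0\quad(j=1,\dots,d).\tag{11}$$
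They give (A2) and the correct marginals. They also cancel the cross terms in $\mathbb E\big(\sum_ic_j(i)\xi_i\big)^2$, so (10) holds with equality. The equations for $i$ involve only the first $i$ elements.

Suppose we have a distribution on pairs $W\subseteq U\subseteq[k-1]$ that satisfies (A1), and satisfies (11) for all $i<k$. For $k=1$ this is the single pair $(\emptyset,\emptyset)$. Extend it by treating element $k$ independently, as in the product model. The support grows by a factor of at most three. Condition (A1) and the earlier equations are preserved. The equations for $i=k$ hold because $\xi_k$ has mean zero and is independent of the earlier elements.

Now group the outcomes into classes $\{(U,W),(U,U\setminus W)\}$. Consider all distributions on these classes in which the mass of each class is split evenly among its members. Each of them satisfies (A1).

The equations (11) for $i\le k$, together with total mass one, form a feasible system of $(d+3)k+1$ linear equations in the nonnegative class masses. Replace the current distribution by a basic feasible solution. It uses at most $(d+3)k+1$ classes.

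The coefficients of each system depend only on $x$, the costs and oracle values, and its right-hand sides are 0 or 1. Thus bit sizes do not accumulate. After $n$ steps we have the required model. ∎

*Proof of Theorem 3.* Take the matroid in which every set is independent. For each $G$, run the deterministic variant of the ascent with the models of Lemma 10. Return the best feasible set among the enumerated sets and the outcomes $R$ of all the models.

By Lemma 8, one of the models has $\mathbb Ef(R)\ge(\frac12-\frac32\varepsilon)\mathrm{OPT}$. By Lemma 9, it has a feasible outcome of value at least $(\frac12-\frac52\varepsilon)\mathrm{OPT}$. Rescale $\varepsilon$. ∎

## 6. Two extensions

**Corollary 11.** Theorems 1–3 hold for every nonnegative submodular function that satisfies (2). This includes the sum of a nonnegative monotone submodular function and a nonnegative symmetric one.

*Proof.* Add an element $*$. Define $f'(S)=f(S)$ if $*\notin S$, and $f'(S)=f(V\setminus S)$ otherwise. Then $f'$ is nonnegative and symmetric.

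For two sets that agree on $*$, the submodular inequality for $f'$ follows from that for $f$. If $*\notin X$ and $*\in Y$, it is exactly (2) for $X$ and $V\setminus Y$.

Apply the theorems to $f'$ with $*$ forbidden: fix its coordinate to 0, make it a loop, or give it a cost exceeding a budget. For the last sentence of the corollary, note that monotone functions satisfy (2), and that (2) is preserved under sums. ∎

**Corollary 12 (online maximization).** Let $f_1,\dots,f_T:2^V\to[0,1]$ be symmetric submodular functions fixed in advance. In round $s$, a learner chooses a base $S_s$ of a given matroid and then receives oracle access to $f_s$. With $O(n)$ value queries per round, it can ensure that for every base $C$,
$$\mathbb E\sum_sf_s(S_s)\ge\frac12\sum_sf_s(C)-n\sqrt T.$$
The same holds for independent sets.

*Proof.* Run the ascent with all elements free and $\eta=1/\sqrt T$. In round $s$, play the swap rounding of $x^s$, which requires no queries, and then compute $\hat g^s$ from $f_s$. All marginals lie in $[-1,1]$. The computation in (9) gives $\sum_s\langle\hat g^s,\mathbf 1_C-x^s\rangle\le2n\sqrt T$. Sum the inequality of Theorem 1 over the rounds and take expectations. ∎

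Our algorithm for general matroids is randomized. Whether $\frac12-\varepsilon$ can be achieved deterministically in that case remains open.
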